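\documentclass[12pt]{amsart}
\usepackage{amssymb,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\B}{{\mathcal B}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\eps}{\epsilon}

\begin{document}

\title[Euclid's algorithm with a fixed numerator]{Euclid's algorithm with a fixed numerator,\\ and equidistribution of sparse Hecke points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that for every large integer $N$, Euclid's algorithm on $(N,m)$ has the expected length and Gauss--Kuzmin statistics for almost all $m\le M$, where $M\le N$, as soon as $\log M/\log\log N\to\infty$. This range is best possible, and replaces the range $M=N^{1-o(1)}$ of David and Shapira. We also show that the lattices $x\equiv Ny \pmod m$ equidistribute once $\log M/(\log\log N)^2\to\infty$, and allow a general base lattice. As a special case, the points $m\alpha+iM^{-\nu}$, $m\le M$, equidistribute on the modular surface for every $\nu>0$ and every real algebraic irrational $\alpha$. Marklof and Str\"ombergsson proved this for almost all $\alpha$, but for explicit $\alpha$ their results stop short of $\nu=2$, even conditionally. The proof combines the larger sieve with the spectral gap for Hecke operators.
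\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Write a rational number as a continued fraction $x=[a_0;a_1,\dots,a_s]$, with $a_s\ge2$ if $s\ge1$, and let $s(x)=s$. Thus $s(N/m)$ is, up to $O(1)$, the number of divisions in Euclid's algorithm on the pair $(N,m)$. For a word $W=(c_1,\dots,c_k)$ of positive integers, let $s_W(x)$ count the $i\ge0$ with $(a_{i+1},\dots,a_{i+k})=W$. The metric theory of continued fractions predicts that a typical fraction with denominator $m$ satisfies
\begin{align}\label{eq:predict}
s(x)\ \sim\ \kappa\log m\qquad\text{and}\qquad s_W(x)\ \sim\ \gamma_W\,\kappa\log m,
\end{align}
where
\[
\kappa:=\frac{12\log2}{\pi^2},\qquad\qquad \gamma_W:=\frac1{\log2}\int_{I_W}\frac{dt}{1+t},
\]
and $I_W\subset[0,1]$ is the interval of numbers whose expansion begins with $W$.

We prove these predictions for the fractions $N/m$, where $N$ is a single integer which may be almost exponentially larger than $m$.

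\begin{theorem}\label{thm:Euclid}
Let $M\le N$ tend to infinity with $\log M/\log\log N\to\infty$, and fix a word $W$. Then for all but $o(M)$ integers $m\le M$ we have
\[
s(N/m)=(\kappa+o(1))\log m\qquad\text{and}\qquad s_W(N/m)=(\gamma_W\kappa+o(1))\log m.
\]
In particular $\sum_{m\le M}s(N/m)\sim\kappa M\log M$.
\end{theorem}

The expansion of $N/m$ encodes a geodesic in the space $X$ of unimodular lattices in $\R^2$, and Theorem \ref{thm:Euclid} concerns averages along this geodesic. For slightly larger $M$ we can also describe its midpoint. Let $\mu$ be the invariant probability measure on $X$.

\begin{theorem}\label{thm:lattice}
Let $M\le N$ tend to infinity with $\log M/(\log\log N)^2\to\infty$. Then the lattices
\[
m^{-1/2}\big\{(x,y)\in\Z^2:\ x\equiv Ny\ ({\rm mod}\ m)\big\},\qquad m\le M,
\]
equidistribute in $X$ with respect to $\mu$.
\end{theorem}

Both statements can fail when $\log M/\log\log N$ stays bounded, as we show in Appendix \ref{app}. So the range in Theorem \ref{thm:Euclid} is sharp. We do not know whether the square in Theorem \ref{thm:lattice} can be removed. The table lists earlier work on \eqref{eq:predict} for a single $N$. In several of these results $m$ is taken coprime to $N$.

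\medskip
\begin{center}
\begin{tabular}{c|l|l|l}
Year & Author(s) & Result & Range\\
\hline
1969 & Heilbronn \cite{Heil} & mean value & $M=N$\\
1975 & Porter \cite{Por} & mean value, second term & $M=N$\\
2005 & Bykovskii \cite{Byk} & almost all $m$ & $M=N$\\
2018 & David--Shapira \cite{DS} & almost all $m$ & $M=N^{1-o(1)}$
\end{tabular}
\end{center}
\medskip

The theorem of David and Shapira applies to any set of $N^{1-o(1)}$ reduced residues modulo $N$. We know of no earlier proof of \eqref{eq:predict} for almost all $m\le N^{1/2}$, say. If one also averages over $N$, then the prediction for $s(x)$ is a theorem of Dixon \cite{Dix}, and there are central limit theorems of Hensley \cite{Hen} and Baladi--Vall\'ee \cite{BV}.

\subsection{Sparse Hecke points}
Let $L\in X$ and let $v$ be a primitive vector of $L$. Then $\Z v+mL$ has index $m$ in $L$, and we put
\[
L_m:=m^{-1/2}(\Z v+mL)\ \in X.
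\]
Theorem \ref{thm:lattice} is the case $L=\Z^2$, $v=(N,1)$. It is well known that the collection of \emph{all} sublattices of index $m$ equidistributes as $m\to\infty$; see \cite{COU}. Here we keep just one sublattice for each $m$. Such sequences were studied by Aka and Shapira \cite{AS}, for $m$ composed of finitely many primes and with $L$ averaged over a closed geodesic. They also resemble the sets built from the Chinese remainder theorem by Hooley \cite{Hoo} and Kowalski--Soundararajan \cite{KS}. Those arguments, however, rely on having at least two choices at many primes.

The lattice $L_m$ contains $m^{-1/2}v$ and $m^{1/2}L$, so neither of these may be short if we want equidistribution. Let $\lambda(L)$ be the length of a shortest nonzero vector of $L$.

\begin{definition}[Admissible]
Let $0<\delta\le\frac14$. The pair $(L,v)$ is \textbf{$\delta$-admissible at scale $M$} if
\[
\lambda(L)\ge M^{-1/2+\delta}\qquad\text{and}\qquad |v|\ge M^{1/2+\delta}.
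\]
\end{definition}

\begin{theorem}\label{thm:Hecke}
Fix $\delta$, and let $M\to\infty$. Suppose $(L,v)$ is $\delta$-admissible at scale $M$, and $(\log\log|v|)^2=o(\log M)$. Then for every bounded continuous function $F$ on $X$,
\[
\frac1M\sum_{m\le M}F(L_m)\ \to\ \int_XF\,d\mu.
\]
\end{theorem}

For real $x$ and $y>0$, write
\[
\Lambda_x:=\{(kx-j,\,k):j,k\in\Z\},\qquad a(y):=\begin{pmatrix}y&0\\0&1/y\end{pmatrix}.
\]
The lattice $\Lambda_xa(\sqrt T)$ lies over the point $x+i/T$ of the modular surface, and it traces out a closed horocycle of length $T$ as $x$ varies. With a base lattice of this form, Theorem \ref{thm:Hecke} takes the following shape.

\begin{corollary}\label{cor:Kron}
Let $\alpha\in\R$ satisfy $|\alpha-j/k|\gg k^{-\tau}$ for all fractions $j/k$, and let $\nu>0$ satisfy $\tau<2+2/\nu$. Put $T=M^\nu$. Then the lattices $\Lambda_{m\alpha}a(\sqrt T)$, $m\le M$, equidistribute in $X$ as $M\to\infty$. If $\tau=2$, the same holds for any $T\ge M^\nu$ with $(\log\log T)^2=o(\log M)$.
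\end{corollary}

By Roth's theorem, this covers every $\nu>0$ when $\alpha$ is an algebraic irrational. The exponent $2+2/\nu$ cannot be increased; see Appendix \ref{app}. Marklof and Str\"ombergsson \cite{MS}, who work on general hyperbolic surfaces with a cusp, proved such equidistribution for each $\nu$ and almost all $\alpha$. For explicit numbers such as $\sqrt2$ they obtained $\nu<1$, extending towards $\nu<2$ given bounds for Fourier coefficients of automorphic forms. Corollary \ref{cor:Kron} removes the restriction on $\nu$ for the modular surface. They also relate $\nu=2$ to the pair correlation problem of Rudnick and Sarnak \cite{RS}. That connection involves unbounded test functions, which we do not treat here.

\subsection{Small sets}
All of the above follows from one technical result, which says that the lattices $L_m$ mostly avoid any set of measure $o(1/\log|v|)$. We need this on congruence covers of $X$.

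\begin{definition}
For squarefree $D$, let $X_D$ be the space of pairs $(L,C)$, where $L\in X$ and $C\subset L/DL$ is a cyclic subgroup of order $D$. Let $\mu_D$ be its $\SL_2(\R)$-invariant probability measure. Given $(L,v)$, let $x_m\in X_D$ be the lattice $L_m$ with the subgroup generated by $m^{-1/2}v$.
\end{definition}

Thus $X_D\cong\Gamma_0(D)\backslash\SL_2(\R)$. Write $U_\rho:=\{h\in\SL_2(\R):\|h-1\|<\rho\}$.

\begin{theorem}\label{thm:small}
Fix $\delta$, and let $M\to\infty$. Suppose $(L,v)$ is $\delta$-admissible at scale $M$, and put $z=\log|v|$. Let $D$ be squarefree and $0<\rho\le1$, and suppose that $z$, $D$ and $1/\rho$ are all $M^{o(1)}$. If $\B\subset X_D$ satisfies
\[
\mu_D(\B\,U_\rho)=o(1/z),
\]
then $x_m\in\B$ for only $o(M)$ integers $m\le M$.
\end{theorem}

\section{Outline of the proof}

We describe how Theorem \ref{thm:small} yields equidistribution, and then how it is proved.

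\subsection*{Proof of Theorem \ref{thm:Hecke}}
Theorem \ref{thm:small} says nothing about sets of fixed positive measure, so we must turn a bias into a rare event. Let $F$ have mean zero. By the Tur\'an--Kubilius inequality, we may replace $m$ by $mq$, with $q$ a prime of size $z^{O(1)}$. We group these primes into batches $q_1,\dots,q_t$ with $t\asymp\log z$. The average
\[
\frac1t\sum_{j\le t}F(L_{mq_j})
\]
depends only on the point $x_m\in X_D$, where $D=q_1\cdots q_t$. At a random point of $X_D$ the terms are conditionally independent, so the average is large with probability $O(z^{-2})$. Now Theorem \ref{thm:small} applies. The requirement $D=M^{o(1)}$ is the source of the square in Theorem \ref{thm:Hecke}.

Extracting a prime factor in this way is the method of Daboussi and K\'atai \cite{Kat}. Playing a concentration inequality over many primes against a weak form of uniformity is an idea from Tao's entropy decrement argument \cite{Tao}.

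\subsection*{Proof of Theorem \ref{thm:Euclid}}
Here the rare event comes for free. The convergents with denominators in a window $[K,KR)$ have abnormal statistics with probability $O(R^{-c})$, and these statistics are determined by the lattice $\Lambda_{N/m}a(K)$. We apply Theorem \ref{thm:small} to each window, with $D=1$ and $R$ a large power of $\log N$. Combining a non-concentration bound with large deviations follows Linnik's ergodic method, as presented in \cite{EMV}.

\subsection*{Proof of Theorem \ref{thm:small}}
Write $m=bp$, with $p$ a prime whose size is a small power of $M$. Then $L_m$ is one of the $p+1$ Hecke neighbours of $L_b$. Which one is determined by $n_b$ modulo $p$, where $n_b\in\Z^2$ gives the coordinates of $b^{-1/2}v$ in a short basis of $L_b$. The vectors $n_b$ rarely coincide, and a nonzero determinant $\det(n_b,n_{b'})$ has only $O(z)$ prime factors. As in Gallagher's larger sieve \cite{Gal}, it follows that for most $p$ they cannot concentrate on $o(p/z)$ lines. This remains true after fixing $n_b$ modulo $D$ and the approximate position of the basis. On the other hand, the spectral gap shows that only $o(p/z)$ neighbours of such a fixed point lie near $\B$.

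\section*{Notation}

We write $f\ll g$ or $f=O(g)$ if $|f|\le cg$ for a constant $c$, and $f\asymp g$ if also $g\ll f$. All limits are taken as $M\to\infty$, and every object not called fixed may depend on $M$. Since our statements hold along arbitrary sequences, the $o(\cdot)$ terms are uniform in these objects. The letters $p,q$ denote primes.

Vectors are rows, $|\cdot|$ is the Euclidean length, and $\|\cdot\|$ is the operator norm. The group $\SL_2(\R)$ acts on $X$ and $X_D$ from the right. For $\rho\le1$ the set $U_\rho$ is symmetric, has Haar measure $\asymp\rho^3$, and contains $U_{\rho/3}U_{\rho/3}$. A \emph{line} in $L/pL$ is a subgroup of order $p$. We use two standard facts about $L\in X$. It has a basis of vectors of length at most $2/\lambda(L)$, and
\begin{align}\label{eq:count}
\#\{w\in L:\ 0<|w|\le r\}\ \ll\ r/\lambda(L)+r^2.
\end{align}

\section{Equidistribution of lattices}

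In this section we deduce Theorems \ref{thm:Hecke} and \ref{thm:lattice} and Corollary \ref{cor:Kron} from Theorem \ref{thm:small}, which is proved in Section \ref{sec:small}.

For a line $\ell\subset L/pL$, let $L'\subset L$ be its preimage, and put $L[\ell]=p^{-1/2}L'$. If $p\nmid D$ then inclusion gives $L'/DL'\cong L/DL$. So a point $x=(L,C)\in X_D$ has $p+1$ neighbours $x[\ell]\in X_D$. Their formation commutes with the action of $\SL_2(\R)$. Since $\Z v+p(\Z v+bL)=\Z v+bpL$, we have
\begin{align}\label{eq:step}
L_{bp}=L_b[\ell],\qquad\text{and}\qquad x_{bp}=x_b[\ell]\quad\text{if }p\nmid D,
\end{align}
where $\ell$ is the line generated by $b^{-1/2}v$. Define the Hecke operator
\[
T_pf(x):=\frac1{p+1}\sum_\ell f(x[\ell]).
\]

\begin{lemma}[Spectral gap]\label{lem:gap}
If $p\nmid D$ and $f\in L^2(X_D,\mu_D)$ has mean zero, then
\[
\|T_pf\|_2\le 2p^{-1/4}\|f\|_2.
\]
\end{lemma}
\begin{proof}
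The orthogonal complement of the constants consists of cusp forms and unitary Eisenstein series. On these, $T_p$ acts by $p^{1/2}(\alpha_p+\alpha_p^{-1})/(p+1)$ with $|\alpha_p|^{\pm1}\le p^{1/4}$, by Gelbart--Jacquet \cite{GJ}. See also \cite{COU}.
\end{proof}

\begin{lemma}[Extracting a prime]\label{lem:TK}
Let $\mathcal P$ be a nonempty set of primes $p\le M^{1/2}$, and put $\mathcal L=\sum_{p\in\mathcal P}1/p$. If $|f|\le1$ then
\[
\sum_{m\le M}f(m)=\frac1{\mathcal L}\sum_{p\in\mathcal P}\ \sum_{b\le M/p}f(bp)+O(M\mathcal L^{-1/2}).
\]
\end{lemma}
\begin{proof}
Let $\omega(m)$ count the primes of $\mathcal P$ dividing $m$. The double sum equals $\sum_{m\le M}f(m)\omega(m)$. Now use Cauchy--Schwarz and the Tur\'an--Kubilius inequality $\sum_{m\le M}(\omega(m)-\mathcal L)^2\ll M\mathcal L$; see \cite[Chapter III.3]{Ten}.
\end{proof}

\begin{proposition}[A batch of primes]\label{prop:batch}
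Assume the hypotheses of Theorem \ref{thm:Hecke}, and put $z=\log|v|$. Fix $\eps\in(0,1)$ and $A\ge4$. Fix a continuous $F:X\to[-1,1]$ of mean zero, constant outside a compact set. Let $t=\lceil4\eps^{-2}\log z\rceil$, and let $q_1,\dots,q_t$ be distinct primes in $[z^4,2z^A]$. Then
\[
\sum_{m\le M}\Big|\frac1t\sum_{j\le t}F(L_{mq_j})\Big|\le(3\eps+o(1))M.
\]
\end{proposition}
\begin{proof}
Let $D=q_1\cdots q_t$. Then $\log D\ll(\log z)^2=o(\log M)$. A point of $X_D$ amounts to a lattice $\Lambda$ together with a line $\ell_j\subset\Lambda/q_j\Lambda$ for each $j$. Define
\[
\Phi(\Lambda,\ell_1,\dots,\ell_t):=\frac1t\sum_{j\le t}F(\Lambda[\ell_j]).
\]
By \eqref{eq:step}, the sum to be estimated is $\sum_{m\le M}|\Phi(x_m)|$.

Under $\mu_D$ the lattice $\Lambda$ has law $\mu$, and given $\Lambda$ the lines $\ell_j$ are independent and uniform. The conditional mean of $\Phi$ is therefore $\Phi_0(\Lambda)=t^{-1}\sum_jT_{q_j}F(\Lambda)$. Lemma \ref{lem:gap}, at level one, gives $\|\Phi_0\|_2\le2/z$. Hence $|\Phi_0|>\eps$ with probability at most $4\eps^{-2}z^{-2}$. By Hoeffding's inequality \cite{Hoe}, an average of $t$ independent variables in $[-1,1]$ differs from its mean by more than $\eps$ with probability at most $2e^{-\eps^2t/2}\le2z^{-2}$. Thus
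\[
\mu_D\{|\Phi|>2\eps\}\ll_\eps z^{-2}.
\]

Fix $\rho\le1$ so that $|F(\Lambda h)-F(\Lambda)|\le\eps$ for all $\Lambda\in X$ and $h\in U_\rho$. Then $\B=\{|\Phi|>3\eps\}$ satisfies $\B U_\rho\subset\{|\Phi|>2\eps\}$. Since $z\to\infty$, Theorem \ref{thm:small} shows that $|\Phi(x_m)|\le3\eps$ for all but $o(M)$ integers $m\le M$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:Hecke} and \ref{thm:lattice}]
As $\mu$ is a probability measure, it suffices to treat compactly supported test functions. So we may take $F$ as in Proposition \ref{prop:batch}. Fix $\eps\in(0,1)$. Let $\mathcal P$ consist of the primes in the intervals $(Q,(1+\eps)Q]$, where $Q=z^4(1+\eps)^i\le z^A$ and $i\ge0$. By Mertens' theorem, we may fix $A$ so large that $\mathcal L\ge\eps^{-2}$.

Consider one interval, and let $\mathcal Q$ be its set of primes. By the prime number theorem, $|\mathcal Q|\ge t$ for large $M$. Since $Q=M^{o(1)}$, the pair $(L,v)$ is $\delta/2$-admissible at scale $M/Q$. Apply Proposition \ref{prop:batch} at this scale, and average over all $t$-element subsets of $\mathcal Q$. This gives
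\[
\sum_{q\in\mathcal Q}\ \sum_{m\le M/Q}F(L_{mq})\ \ll\ \eps M\sum_{q\in\mathcal Q}\frac1q,
\]
with an absolute implied constant. Replacing $M/Q$ by $M/q$ introduces an error of the same size. We sum over the intervals and apply Lemma \ref{lem:TK}, obtaining $\sum_{m\le M}F(L_m)\ll\eps M$ for large $M$. This proves Theorem \ref{thm:Hecke}.

Theorem \ref{thm:lattice} follows, since $(\Z^2,(N,1))$ is $\frac14$-admissible at scale $M\le N$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:Kron}]
Put $K=\sqrt{MT}$, and take $L=\Lambda_\alpha a(K)$ and $v=(K,0)$. Since
\[
\Z(1,0)+m\Lambda_\alpha=\{(km\alpha-j,\,km):j,k\in\Z\},
\]
we have $L_m=\Lambda_{m\alpha}a(K/\sqrt m)$. So the lattices in question are $L_m\,a(\sqrt{m/M})$.

We have $|v|\ge M^{(1+\nu)/2}$, and the hypothesis on $\alpha$ gives
\[
\lambda(L)\ \gg\ \min_{k\ge1}\max(Kk^{1-\tau},\,k/K)\ \ge\ K^{2/\tau-1}.
\]
The condition $\tau<2+2/\nu$ is equivalent to $(1+\nu)(1-2/\tau)<1$. So in both cases of the corollary, Theorem \ref{thm:Hecke} applies at scale $\theta M$ for each fixed $\theta\in(0,1]$.

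Let $F$ be continuous and compactly supported, and fix a large integer $J$. For $1\le j<J$, the lattices $L_m$ with $jM/J<m\le(j+1)M/J$ equidistribute, and hence so do their translates by $a(\sqrt{j/J})$. In this range $a(\sqrt{m/M})\in a(\sqrt{j/J})\,U_{O(1/j)}$. Summing over $j$, and using the uniform continuity of $F$ as $J\to\infty$, gives the result.
\end{proof}

\section{Statistics of continued fractions}

In this section we deduce Theorem \ref{thm:Euclid} from Theorem \ref{thm:small}. Fix a word $W$ of length $k$; implied constants may depend on it. We allow the empty word, for which $\gamma_W=1$ and $s_W(x)=s(x)+1$.

For real $x$, let $P_i/Q_i$ be its convergents, with $Q_0=1$ and $(P_{-1},Q_{-1})=(1,0)$. Put
\[
c(x;K,K'):=\#\{i\ge0:\ K\le Q_i<K',\ \ (a_{i+1},\dots,a_{i+k})=W\}.
\]
Since $Q_{i+2}\ge2Q_i$, we always have
\begin{align}\label{eq:trivial}
c(x;K,K')\ll 1+\log(K'/K).
\end{align}

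\begin{lemma}[Large deviations]\label{lem:LD}
For each $\eps>0$ there is $\sigma>0$ such that, for $R\ge2$, the $1$-periodic set
\[
\mathcal A_R:=\big\{x\in\R:\ |c(x;1,R)-\gamma_W\kappa\log R|>\eps\log R\big\}
\]
meets $[0,1)$ in $O(R^2)$ intervals or points, of total length $O_\eps(R^{-\sigma})$.
\end{lemma}
\begin{proof}
There are $O(R^2)$ words $(a_1,\dots,a_i)$ with $Q_i<R$. On $[0,1)$ each of them contributes the indicator function of an interval to $c(x;1,R)$. This proves the first claim.

The second claim is standard, and we recall the argument. Under the Gauss measure the partial quotients are stationary and $\psi$-mixing \cite[\S1.3]{IK}. In particular, if $f\ge0$ depends on $a_1,\dots,a_n$ and $g\ge0$ depends on $a_{n+h},a_{n+h+1},\dots$, then
\[
\E fg\le(1+\psi(h))\,\E f\,\E g,\qquad\text{where }\psi(h)\to0\text{ as }h\to\infty.
\]
Let $\phi$ be a function of finitely many partial quotients, with mean zero and a finite exponential moment. Let $\phi_1,\phi_2,\dots$ be its shifts. Given $\eta>0$, choose $\theta>0$ with $\E e^{\pm\theta\phi}\le e^{\theta\eta/3}$, and then $h$ with $1+\psi(h)\le e^{\theta\eta/3}$. Split the indices $i\le n$ into boundedly many progressions, along which the blocks of partial quotients are at least $h$ apart. Markov's inequality on each progression shows that $|\phi_1+\dots+\phi_n|\le\eta n$, outside a set whose measure is exponentially small in $n$.

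We apply this, after subtracting the mean, to the indicator function of $I_W$ and to $\log[a_1;a_2,\dots,a_r]$ for large fixed $r$. Recall that
\[
\log Q_n=\sum_{i\le n}\log[a_i;a_{i+1},\dots]+O(1).
\]
Each term here has mean $1/\kappa$, and truncation after $r$ partial quotients changes it by $O(2^{-r})$. So for any fixed $\eta>0$, outside an exponentially small set, $|\log Q_n-n/\kappa|\le\eta n$ and the number of occurrences of $W$ with $i<n$ is within $\eta n$ of $\gamma_Wn$. Taking $n=\lfloor(\kappa\pm\eps/2)\log R\rfloor$, with $\eps$ small and $\eta$ small in terms of $\eps$, completes the proof.
\end{proof}

\begin{proposition}[One window]\label{prop:window}
For each $\eps\in(0,1)$ there is $\sigma'>0$ with the following property. For large $R$ there is a set $\B\subset X$ with $\mu(\B\,U_{R^{-3}})\ll_\eps R^{-\sigma'}$, such that
\[
c(x;K,KR)=(\gamma_W\kappa+O(\eps))\log R
\]
whenever $x\in\R$, $K\ge1$ and $\Lambda_xa(K)\notin\B$.
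\end{proposition}
\begin{proof}
Put $\sigma'=\min(\sigma,\eps)/5$, $H=R^{\sigma'}$ and $\rho=R^{-3}$. Let $\B_1$ be the set of lattices with a nonzero vector in one of the rectangles $[-1/H,1/H]\times[-1,1]$ and $[-1,1]\times[-1/H,1/H]$. Let $\B_2$ be the set of lattices $\Z^2g$, where $g=(g_{ij})\in\SL_2(\R)$ satisfies
\begin{align}\label{eq:B2}
\frac1{2H}\le|g_{21}|\le1,\qquad|g_{22}|\le1,\qquad|g_{11}/g_{21}|\le2H^2,
\end{align}
and $|g_{11}/g_{21}|\in\mathcal A_R$. We take $\B=\B_1\cup\B_2$.

A lattice in $\B_1U_\rho$ has a nonzero vector in a fixed region of area $O(1/H)$. By Siegel's formula \cite{Sie}, the mean number of such vectors equals the area. So $\mu(\B_1U_\rho)\ll1/H$.

Next, let $g$ satisfy \eqref{eq:B2} and let $h\in U_\rho$. The second row of $g'=gh$ is bounded, and
\[
\frac{g'_{11}}{g'_{21}}-\frac{g_{11}}{g_{21}}=\frac{-h_{21}}{g_{21}g'_{21}}\ \ll\ \rho H^2.
\]
In the coordinates $(g_{11}/g_{21},\,g_{21},\,g_{22})$, Haar measure is a multiple of Lebesgue measure. So Lemma \ref{lem:LD} gives
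\[
\mu(\B_2U_\rho)\ \ll_\eps\ H^2(R^{-\sigma}+R^2\cdot\rho H^2)\ \ll\ 1/H.
\]

Now suppose $\Lambda_xa(K)\notin\B$. Let $i$ be the largest index with $Q_i\le K$. The vectors
\[
w_j=\big(K(Q_jx-P_j),\ Q_j/K\big),\qquad j=i-1,\ i,
\]
form a basis of this lattice. As the lattice is not in $\B_1$, the first coordinate of $w_i$ is nonzero, so the expansion of $x$ continues beyond index $i$. We have
\[
\frac1{2Q_{j+1}}\le|Q_jx-P_j|\le\frac1{Q_{j+1}}\qquad(j=i-1,\ i).
\]
Since $w_i$ lies in neither rectangle, we deduce that
\[
K/H\le Q_i\le K<Q_{i+1}\le HK.
\]
Hence the matrix $g\in\SL_2(\R)$ with rows $\pm w_{i-1}$ and $w_i$ satisfies \eqref{eq:B2}. Moreover $|g_{11}/g_{21}|$ is the complete quotient $\xi=[a_{i+1};a_{i+2},\dots]$. As the lattice is not in $\B_2$, we have $\xi\notin\mathcal A_R$.

Let $Q'_j$ be the denominators of the convergents to $\xi$. Then $Q_{i+1}Q_j'\le Q_{i+1+j}\le2Q_{i+1}Q_j'$, and so $KQ_j'\le Q_{i+1+j}\le2HKQ'_j$. By \eqref{eq:trivial} we conclude
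\[
c(x;K,KR)=c(\xi;1,R)+O(\log H)=(\gamma_W\kappa+O(\eps))\log R.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Euclid}]
Fix $0<\eps\le\frac14$. Let $u=\log M/\log\log N$ and
\[
R=(\log N)^{\sqrt u}=M^{1/\sqrt u}.
\]
Let $\mathcal J$ be the set of integers $j$ with $R^{|j|}\le M^{1/2-\eps}$, so that $|\mathcal J|\log R=(1-2\eps+o(1))\log M$. For $j\in\mathcal J$ take
\[
L=\Z^2a(R^j),\qquad v=(N,1)\,a(R^j).
\]
Since $N\ge M$, this pair is $\eps$-admissible at scale $M$, and $\log|v|\le2\log N$. Also
\[
\Z(N,1)+m\Z^2=\{(lN-nm,\,l):l,n\in\Z\},\qquad\text{so}\qquad L_m=\Lambda_{N/m}\,a(R^j\sqrt m).
\]

We have $R=M^{o(1)}$ and $R^{-\sigma'}=o(1/\log N)$. So Theorem \ref{thm:small} applies to the set $\B$ of Proposition \ref{prop:window}, with $D=1$ and $\rho=R^{-3}$. Uniformly in $j\in\mathcal J$, all but $o(M)$ integers $m\le M$ with $R^j\sqrt m\ge1$ therefore satisfy
\begin{align}\label{eq:window}
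c\big(N/m;\,R^j\sqrt m,\,R^{j+1}\sqrt m\big)=(\gamma_W\kappa+O(\eps))\log R.
\end{align}
By Markov's inequality, all but $o(M)$ integers $m\le M$ exceed $M/R$ and satisfy \eqref{eq:window} for all but $o(|\mathcal J|)$ values of $j$. For such $m$ the windows partition a range $[M^{\eps+o(1)},M^{1-\eps+o(1)})$, while every denominator $Q_i$ lies in $[1,M]$. We use \eqref{eq:trivial} for the two ends and for the remaining windows, and obtain
\[
s_W(N/m)=(\gamma_W\kappa+O(\eps))\log m.
\]
Since $\eps$ is arbitrary, this proves the first two claims. The mean value follows, because $s(N/m)\ll\log M$ for every $m\le M$.
\end{proof}

\section{Larger sieve lemmas}\label{sec:sieve}

In this section we collect the arithmetic input for Theorem \ref{thm:small}. Throughout, $(L,v)$ is $\delta$-admissible at scale $M$, and $z=\log|v|=M^{o(1)}$. We fix $0<\eta<\delta/2$ and let
\[
Y=M^{\eta/100},\qquad M^{1-\delta/2}\le B\le M.
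\]
Call an integer $b\le B$ \emph{good} if $\lambda(L_b)\ge1/Y$.

\begin{lemma}[Most indices are good]\label{lem:good}
All but $o(B)$ integers $b\le B$ are good.
\end{lemma}
\begin{proof}
Let $f$ be the completely additive function with $f(p)=\log\min(p,z)$. Then
\[
\frac1B\sum_{b\le B}f(b)\le\sum_{p\le M}\frac{\log\min(p,z)}{p-1}\ \ll\ \log z\,\Big(1+\log\frac{\log M}{\log z}\Big)=o(\log M).
\]
So we may discard the $o(B)$ integers with $f(b)>\frac14\log Y$.

If $b$ is not good, there is a nonzero $w\in\Z v+bL$ with $|w|\le\sqrt B/Y$. This is shorter than the primitive vector $v$, so it is not parallel to $v$. Hence $n=\det(w,v)$ is a nonzero integer, divisible by $b$, with $|n|\le|v|^2$. In particular $n$ has $O(z)$ prime factors. The number of $b\mid n$ with $f(b)\le\frac14\log Y$ is thus at most
\[
Y^{1/2}\sum_{b\mid n}e^{-2f(b)}\le Y^{1/2}\prod_{p\mid n}\Big(1-\frac1{\min(p,z)^2}\Big)^{-1}\ \ll\ Y^{1/2}.
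\]
Since $1/\lambda(L)\le M^{1/2-\delta}\le\sqrt B$, there are $O(B/Y)$ choices of $w\in L$ by \eqref{eq:count}. This leaves $O(BY^{-1/2})$ integers $b$.
\end{proof}

For each good $b$ choose $g_b\in\SL_2(\R)$ with $L_b=\Z^2g_b$ and $\|g_b\|\le3Y$. Define the primitive vector $n_b\in\Z^2$ by
\[
b^{-1/2}v=n_b\,g_b.
\]
Since $\|g_b^{-1}\|=\|g_b\|$, we have
\begin{align}\label{eq:nsize}
\frac{|v|}{3Y\sqrt B}\ \le\ |n_b|\ \le\ 3Y|v|.
\end{align}

\begin{lemma}[Few coincidences]\label{lem:distinct}
For each $n\in\Z^2$, there are $O(BM^{-\delta})$ good $b\le B$ with $n_b=n$.
\end{lemma}
\begin{proof}
We may assume that $n=(n',n'')$ is primitive and satisfies \eqref{eq:nsize}. If $n_b=n$, then the rows $w',w''$ of $b^{1/2}g_b$ lie in $L$, have length at most $3Y\sqrt B$, and satisfy
\[
n'w'+n''w''=v,\qquad\det(w',w'')=b.
\]
So it suffices to count such pairs. As $n'$ and $n''$ are coprime, any two of them differ by $(n''w,-n'w)$ for some $w\in L$. By \eqref{eq:nsize},
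\[
|w|\ \ll\ Y\sqrt B/|n|\ \ll\ Y^2B/|v|\ \le\ Y^2BM^{-1/2-\delta}.
\]
By \eqref{eq:count} and admissibility, the number of such $w$ is $O(1+Y^4BM^{-2\delta})=O(BM^{-\delta})$.
\end{proof}

\begin{proposition}[Larger sieve]\label{prop:sieve}
Partition the good $b\le B$ into $I$ classes. Let $P\ge2$ satisfy $IP\le M^\delta$. For each class $\iota$ and each prime $p\in(P,2P]$, let $E_{\iota,p}$ be a set of at most $\beta(p+1)$ lines in $\F_p^2$. Then the number of pairs $(b,p)$ such that $n_b$ generates a line in $E_{\iota,p}$, where $\iota$ is the class of $b$, is
\[
\ll\ (\beta z)^{1/2}\,\frac{BP}{\log P}.
\]
\end{proposition}
\begin{proof}
Let $B_\iota$ be the size of the class $\iota$. Let $r_\iota(p,\ell)$ count the $b$ in this class for which $n_b$ generates the line $\ell$ modulo $p$. Then $\sum_{p,\ell}r_\iota(p,\ell)^2$ counts triples $(b,b',p)$, with $b,b'$ in the class and $p\mid\det(n_b,n_{b'})$.

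If the determinant is nonzero, it has size at most $|v|^3$ by \eqref{eq:nsize}, and so has $O(z/\log P)$ prime factors exceeding $P$. If it vanishes then $n_{b'}=\pm n_b$, and Lemma \ref{lem:distinct} applies. Therefore
\[
\sum_{P<p\le2P}\ \sum_\ell r_\iota(p,\ell)^2\ \ll\ \frac{B_\iota^2z+B_\iota BPM^{-\delta}}{\log P}.
\]
Also $\sum_p|E_{\iota,p}|\ll\beta P^2/\log P$. By Cauchy--Schwarz, the number of pairs in question is
\[
\sum_\iota\sum_p\sum_{\ell\in E_{\iota,p}}r_\iota(p,\ell)\ \ll\ \frac{\beta^{1/2}P}{\log P}\sum_\iota\Big(B_\iota z^{1/2}+(B_\iota BPM^{-\delta})^{1/2}\Big).
\]
The result follows from $\sum_\iota B_\iota\le B$, $\ \sum_\iota B_\iota^{1/2}\le(IB)^{1/2}$ and $IP\le M^\delta$.
\end{proof}

\section{Hecke points in small sets}\label{sec:small}

In this section we prove Theorem \ref{thm:small}. Write $V=U_{\rho/3}$. We first bound the number of neighbours of a given point which lie near $\B$.

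\begin{lemma}\label{lem:neigh}
Let $x\in X_D$ have underlying lattice $\Z^2g$, where $\|g\|\le3Y$ and $Y\ge1$. If $p\nmid D$ then
\[
\frac{\#\{\ell:\ x[\ell]\in\B V\}}{p+1}\ \le\ \mu_D(\B U_\rho)+O\big(p^{-1/4}DY^3\rho^{-3/2}\big).
\]
\end{lemma}
\begin{proof}
Let $f$ be the indicator function of the open set $\B U_\rho$. If $x[\ell]\in\B V$ and $h\in V$, then $x[\ell]h\in\B U_\rho$. So the left side is at most $T_pf(xh)$, for every $h\in V$.

Let $r=c\rho Y^{-2}$, for a small absolute constant $c>0$. If $h,h'\in U_r$ and $xh=xh'$, then $gh'h^{-1}g^{-1}$ is an integer matrix at distance less than $1$ from the identity, and so $h=h'$. The cover $X_D\to X$ has degree at most $D^2$. Hence $\mu_D(xU_r)\gg r^3D^{-2}$. By Cauchy--Schwarz and Lemma \ref{lem:gap}, the average of $T_pf$ over $xU_r$ is at most
\[
\mu_D(\B U_\rho)+2p^{-1/4}\mu_D(xU_r)^{-1/2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:small}]
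Fix $0<\eta<\delta/2$, and put $Y=M^{\eta/100}$. Let $M^\eta\le P\le M^{\delta/2}$ and $B=M/P$, so that Section \ref{sec:sieve} applies. We claim that, uniformly in $P$,
\begin{align}\label{eq:claim}
\#\{(b,p):\ b\le B,\ \ P<p\le2P,\ \ x_{bp}\in\B\}=o\Big(\frac M{\log P}\Big).
\end{align}
By Lemma \ref{lem:good}, we may restrict to good $b$. Note that $p>D$ for large $M$.

The set $\{g\in\SL_2(\R):\|g\|\le6Y\}$ has Haar measure $O(Y^2)$. By taking a maximal separated subset, we may therefore cover $\{\|g\|\le3Y\}$ by $O(Y^2\rho^{-3})$ translates $gV$, with $\|g\|\le3Y$. Assign to each good $b$ one translate containing $g_b$. Partition the good $b$ according to this translate and the residue of $n_b$ modulo $D$. The number of classes is
\[
I\ \ll\ Y^2\rho^{-3}D^2=M^{\eta/50+o(1)},
\]
so $IP\le M^\delta$ for large $M$.

A class $\iota$, with translate $gV$ and residue $n$, determines a point $x^\iota\in X_D$. This is the lattice $\Z^2g$ with the subgroup generated by $ng$. We identify lines in this lattice modulo $p$ with lines in $\F_p^2$, and put
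\[
E_{\iota,p}:=\{\ell:\ x^\iota[\ell]\in\B V\}.
\]
By Lemma \ref{lem:neigh} we have $|E_{\iota,p}|\le\beta(p+1)$, where
\[
\beta=\mu_D(\B U_\rho)+M^{-\eta/4+3\eta/100+o(1)}=o(1/z).
\]

If $b$ lies in the class $\iota$, then $g_b=gh$ and $x_b=x^\iota h$ for some $h\in V$. By \eqref{eq:step} we get $x_{bp}=x^\iota[\ell]\,h$, where $\ell$ is the line generated by $n_b$ modulo $p$. So $x_{bp}\in\B$ forces $\ell\in E_{\iota,p}$. Since $\beta z=o(1)$, Proposition \ref{prop:sieve} now gives \eqref{eq:claim}.

Finally, let $P$ run over the powers of two in $[M^\eta,M^{\delta/2}]$, and let $\mathcal P$ be the set of primes in the intervals $(P,2P]$. Then $\sum_P1/\log P\ll_\eta1$, and $\mathcal L=\log(\delta/2\eta)+o(1)$ by Mertens' theorem. Lemma \ref{lem:TK} and \eqref{eq:claim} give
\[
\limsup_{M\to\infty}\ \frac1M\,\#\{m\le M:\ x_m\in\B\}\ \ll\ \Big(\log\frac\delta{2\eta}\Big)^{-1/2},
\]
with an absolute implied constant. Letting $\eta\to0$ completes the proof.
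\end{proof}

\appendix
\section{Optimality of Theorem \ref{thm:Euclid} and Corollary \ref{cor:Kron}}\label{app}

In this appendix we give the examples mentioned in the introduction.

\begin{proposition}
For each fixed $u\ge1$ there are $M\le N$ tending to infinity, with $\log M/\log\log N\to u$, for which the conclusions of Theorems \ref{thm:Euclid} and \ref{thm:lattice} both fail.
\end{proposition}
\begin{proof}
Let $y\to\infty$, and put $M=y^u$ and $N=\prod_{p\le y}p^{\lfloor\log M/\log p\rfloor}$. Then $\log N\asymp_uy$ by Chebyshev's estimates. Every $m\le M$ with no prime factor exceeding $y$ divides $N$. There are $\gg_uM$ such $m$, by Dickman's theorem \cite[Chapter III.5]{Ten}. For each of them $s(N/m)=0$, and the lattice in Theorem \ref{thm:lattice} contains the vector $(0,m^{-1/2})$.
\end{proof}

\begin{proposition}
Let $\nu>0$ and $\tau>2+2/\nu$. If $|\alpha-j/k|\le k^{-\tau}$ for infinitely many fractions $j/k$, then the lattices $\Lambda_{m\alpha}a(M^{\nu/2})$, $m\le M$, do not equidistribute.
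\end{proposition}
\begin{proof}
Given such a fraction, take $M=\lceil k^{\tau/(1+\nu)}\rceil$. For each $m\le M$, the lattice contains
\[
\big(M^{\nu/2}m(k\alpha-j),\ \ kM^{-\nu/2}\big).
\]
Both coordinates are $O(k^{1-\tau\nu/(2+2\nu)})=o(1)$. So along this sequence of $M$, all the lattices leave every compact set.
\end{proof}

\end{document}
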